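\documentclass{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\T{{\mathcal T}}
\def\Er{{\mathcal E}}
\def\Fl{{\mathcal F}}
\def\sU{{\mathsf U}}
\def\sV{{\mathsf V}}
\def\sR{{\mathsf R}}
\def\eps{\varepsilon}
\def\vs{\varsigma}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title[Soliton resolution beyond wave breaking]{Soliton resolution beyond wave breaking for the Camassa--Holm equation with linear dispersion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove soliton resolution for the Camassa--Holm equation with nonzero linear dispersion, for every global $H^1$ weak solution that satisfies the local energy inequality. This covers the dissipative solutions, which lose energy when waves break and whose flow is not isospectral. The data are subject to no smallness, decay, sign or genericity condition. The solution splits into a finite or countable family of solitary waves and a remainder that tends to zero uniformly, and also in $H^1$ outside the cone of group velocities. For dissipative solutions all the solitary waves are smooth. We deduce that the smooth solitons are asymptotically stable in $H^1$, whether or not the perturbed solution breaks.
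\end{abstract}

\maketitle

\section{Introduction}
The Camassa--Holm equation
\begin{equation}\label{CH0}
u_t-u_{txx}+2\kappa u_x+3uu_x=2u_xu_{xx}+uu_{xxx},\qquad (t,x)\in\R_+\times\R,
\end{equation}
describes unidirectional waves in shallow water, the constant $\kappa$ being related to the critical wave speed (\cite{CH}, \cite{CL}). We assume throughout that $\kappa>0$. The case $\kappa<0$ follows by changing $u(t,x)$ into $-u(t,-x)$. Since $\kappa+u(t,x-\kappa t)$ solves the equation with $\kappa=0$, one may also view \eqref{CH0} as the dispersionless equation on a nonzero background. Smooth solutions conserve
\[
E(u)=\int_\R u^2+u_x^2\qquad\text{and}\qquad F(u)=\int_\R u^3+uu_x^2+2\kappa u^2 .
\]
With $p=\frac12e^{-|x|}$, the equation takes the form
\begin{equation}\label{CH}
u_t+uu_x+P_x=0,\qquad P=P(u)=p*\bigl(u^2+\tfrac12u_x^2+2\kappa u\bigr),
\end{equation}
which makes sense in $H^1(\R)$.

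The linearized equation is dispersive, with group velocities filling $[-\kappa/4,2\kappa]$. For each $c\in\R\setminus[0,2\kappa]$ there is a solitary wave $Q_c(x-ct)$, see \cite{Le}. The profile $Q_c\in H^1(\R)$ is even, strictly monotone on $\R_+$, and is determined by
\begin{equation}\label{Q}
(c-Q_c)(Q_c')^2=Q_c^2(c-2\kappa-Q_c),\qquad Q_c(0)=\begin{cases}c-2\kappa&\text{if }c>2\kappa,\\ c&\text{if }c<0.\end{cases}
\end{equation}
It satisfies
\begin{equation}\label{Q2}
\tfrac12Q_c^2+P(Q_c)=cQ_c .
\end{equation}
For $c>2\kappa$ it is a smooth \emph{soliton}, which tends to the peakon $ce^{-|x|}$ as $\kappa\to0$. For $c<0$ it is a \emph{cuspon}, with $Q_c(x)-c$ of order $|x|^{2/3}$ near the origin.

Smooth solutions may break in finite time (see \cite{LLY} for a recent criterion), and the continuation after breaking is not unique. Global conservative solutions were constructed in \cite{BC1} for $\kappa=0$ and in \cite{HR} for general $\kappa$. Global dissipative solutions, in which the energy that concentrates at breaking is lost, were constructed by vanishing viscosity in \cite{XZ}, \cite{CHK} and by characteristics in \cite{BC2}, \cite{GHR}; the papers \cite{CHK} and \cite{GHR} cover $\kappa\ne0$.

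The soliton resolution conjecture predicts that all these solutions eventually split into solitary waves and radiation. For $\kappa=0$ there is no radiation. In that case Molinet \cite{Mo} proved that the almost localized solutions with nonnegative momentum $u-u_{xx}$ are peakons, and deduced the asymptotic stability of peakons and of trains of peakons by the method of Martel and Merle \cite{MM}. Under decay assumptions, the splitting into peakons of the isospectral flow was obtained in \cite{ET} and \cite{E}. For $\kappa>0$, the long-time asymptotics were computed in \cite{BKST} by the Riemann--Hilbert method, for smooth decaying data with $u-u_{xx}+\kappa>0$. This condition prevents breaking. The solitons are orbitally stable \cite{CS}, and the asymptotic stability of solitons and multi-solitons was proved recently in \cite{CLLW}. For cuspons we refer to \cite{Cusp} and \cite{KK}.

None of these results describes a dissipative solution after it has broken. For such a solution the spectrum of the Lax operator changes with time, in a way that cannot be read from the data, and the breaking may go on forever. Apart from local decay statements (\cite{XZ}, \cite{ACKM}), we know of no earlier result on its long-time behaviour.

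In this paper we prove soliton resolution for these solutions. As in \cite{Mo}, we first classify the objects that can appear at infinite time and then deduce the asymptotics. We use neither uniqueness nor any particular construction of the solution, but only the following properties.

\begin{definition}\label{def}
A \emph{weak solution} is a real function $u\in C([0,\infty[\times\R)\cap L^\infty(\R_+;H^1(\R))$ that solves \eqref{CH} in the sense of distributions. Its \emph{energy defect} is the distribution on $]0,\infty[\times\R$
\begin{equation}\label{D}
D=-\partial_t(u^2+u_x^2)-\partial_x\Fl(u),\qquad \Fl(u)=uu_x^2+2uP-2\kappa u^2 .
\end{equation}
We call $u$ \emph{admissible} if $D$ is a finite measure, and \emph{dissipative} if $u_x\le C(1+1/t)$ almost everywhere for some $C>0$.
\end{definition}

Conservative solutions have $D=0$. We check in Lemma \ref{adm} that dissipative solutions satisfy the local energy inequality $D\ge0$, and that this inequality implies admissibility. By \cite{CHK}, every $u_0\in H^1(\R)$ gives rise to a dissipative solution.

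Our first result is a rigidity property of the asymptotic profiles. It requires no localization of the solution.

\begin{theorem}\label{rigid}
Let $u$ be an admissible solution, and let $t_n\to+\infty$ and $x_n\in\R$ satisfy $x_n/t_n\to c_\infty\in[-\infty,+\infty]$. Then a subsequence of $u(t_n,\cdot+x_n)$ converges strongly in $H^1_{loc}(\R)$. The limit is zero, or else $c_\infty\in\R\setminus[0,2\kappa]$ and the limit is a translate of $Q_{c_\infty}$.
\end{theorem}

\begin{remark}
It follows that there are no admissible breathers. If $u(t+T,\cdot+X)=u(t)$ for all $t$, then each $u(t)$ is zero or a translate of $Q_{X/T}$, and \eqref{Q2} gives $u_t+\frac XTu_x=0$.
\end{remark}

The main result is the following.

\begin{theorem}\label{main}
Let $u$ be an admissible solution. There exists a finite (possibly empty) or countable family of speeds $c_j\in\R\setminus[0,2\kappa]$ and of $C^1$ functions $x_j$ such that $\sum_jE(Q_{c_j})<\infty$ and, as $t\to+\infty$,
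\begin{equation}\label{loc}
\dot x_j(t)\to c_j,\quad |x_i(t)-x_j(t)|\to\infty\ \ (i\ne j),\quad u(t,\cdot+x_j(t))\to Q_{c_j}\text{ in }H^1_{loc}(\R).
\end{equation}
For $\delta>0$, let $S_\delta(t)$ be the finite sum of the waves $Q_{c_j}(\cdot-x_j(t))$ with $|Q_{c_j}(0)|>\delta$. Then
\begin{equation}\label{sup}
\limsup_{t\to+\infty}\|u(t)-S_\delta(t)\|_{L^\infty(\R)}\le\delta
\end{equation}
and, for every $\theta>\delta$,
\begin{equation}\label{cone}
\lim_{t\to+\infty}\|u(t)-S_\delta(t)\|_{H^1(\R\setminus[-(\frac\kappa4+\theta)t,\,(2\kappa+\theta)t])}=0 .
\end{equation}
If $u$ is dissipative, then $c_j>2\kappa$ for all $j$, so that only smooth solitons occur.
\end{theorem}

\begin{remark}
By \eqref{sup}, $\|u(t)-S_{\delta(t)}(t)\|_{L^\infty}\to0$ if $\delta(t)$ tends to $0$ slowly enough. The cone in \eqref{cone} is the region occupied by linear waves. We obtain no rate of convergence, and we do not claim that the $c_j$ are distinct or that $x_j(t)-c_jt$ converges.
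\end{remark}

Finally, a soliton survives the breaking of small perturbations.

\begin{theorem}\label{stab}
Let $c>2\kappa$, $0<\theta<c-2\kappa$ and $\eps_0>0$. There exists $\eps_1>0$ with the following property. If $u$ is a weak solution with $D\ge0$, $E(u(t))\le E(u(0))$ for all $t\geq0$ and $\|u(0)-Q_c\|_{H^1}\le\eps_1$, then
\[
\sup_{t\ge0}\inf_{y\in\R}\|u(t)-Q_c(\cdot-y)\|_{H^1}\le\eps_0 .
\]
Moreover, there exist $c^*$ with $|c^*-c|\le\eps_0$ and a $C^1$ function $x(\cdot)$ with $\dot x(t)\to c^*$ such that
\[
\lim_{t\to+\infty}\|u(t)-Q_{c^*}(\cdot-x(t))\|_{H^1(](2\kappa+\theta)t,+\infty[)}=0 .
\]
\end{theorem}

Let us describe the proof. For a weak solution the Lax connection is not flat: its curvature is a multiple of the measure $D$. We therefore use no scattering data, and work with a spectral parameter $k$ that stays off the spectrum. To each such $k$ we attach a density which is conserved up to an error controlled by $|D|$. We show that it is essentially positive and essentially transported at the speed
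\[
\nu(k)=\frac{\im(k\,c(k))}{\im k},\qquad c(k)=\frac{2\kappa}{1+4k^2}.
\]
The errors in these two statements become negligible as $k$ approaches the real or the imaginary axis, uniformly in time. Now $\nu(k)$ tends to the group velocity in the first case and to the speed of a solitary wave in the second. Letting first $t\to\infty$ and then $k$ tend to an axis, we find that an asymptotic profile is reflectionless and has at most one eigenvalue. This identifies it.

Several ideas come from earlier work. The quadratic spectral problem and its formulation as a first order system are due to Eckhardt and Kostenko (\cite{EK}, \cite{E}). Conservation laws built from the resolvent are used for KdV by Killip and Vi\c{s}an \cite{KV}. Identity \eqref{key} below is a deterministic relative of Kotani's identity \cite{Ko}, and Lemma \ref{band} is a local sum rule in the spirit of Deift and Killip \cite{DK}. That limit points should be reflectionless is suggested by Remling's theorem on spatial translates \cite{R}, and Subsection \ref{class} follows Craig's use of the Green function \cite{Cr}. Measures of dissipation for weak solutions were studied by Jamr\'oz \cite{J}.

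Section \ref{s2} introduces the Lax pair of a weak solution. The transport estimates are proved in Section \ref{s3}, and Theorems \ref{rigid}, \ref{main} and \ref{stab} in Sections \ref{s4}, \ref{s5} and \ref{s6} respectively. Two regularization arguments are postponed to the appendix.

\section{Weak solutions and their Lax pair}\label{s2}
Let $u$ be a weak solution. The letter $C$ denotes positive constants that may depend on $\kappa$, on $E_0=\sup_tE(u(t))$ and on the ranges of parameters specified below, but never on $t$.

Since $P$ and $P_x$ are bounded in $L^2\cap L^\infty$, we have $u_t\in L^\infty(\R_+;L^2)$. Hence $u$ is Lipschitz with values in $L^2$, weakly continuous with values in $H^1$, and
\begin{equation}\label{holder}
|u(t,x)-u(t',x')|\le C(|t-t'|+|x-x'|)^{1/2}.
\end{equation}
Set $\sigma=u_x^2$. Subtracting from \eqref{D} the product of \eqref{CH} by $-2u$, we see that \eqref{D} is equivalent to
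\begin{equation}\label{sig}
\sigma_t+(u\sigma)_x=2u_x(u^2+2\kappa u-P)-D .
\end{equation}

\begin{lemma}\label{adm}
If $u$ is dissipative, then $D\ge0$. If $D\ge0$, then $u$ is admissible.
\end{lemma}

The proof is in the appendix. From now on $u$ is admissible. We denote by $\T\subset\,]0,\infty[$ the set of Lebesgue points of $t\mapsto u(t)\in H^1$, which has full measure. We write $f^\eps$ for the convolution of $f$ in $(t,x)$ with a smooth probability density $\eps^{-2}\omega(t/\eps)\omega(x/\eps)$, where $\omega$ is supported in $[-1,1]$.

\subsection{The curvature}
For $z\in\C\setminus\{0\}$ and $c=1/(2z)$, we set
\[
U=\begin{pmatrix}a&1\\b&-a\end{pmatrix},\qquad W=\begin{pmatrix}0&-c\\w&0\end{pmatrix},\qquad V=W-uU,\qquad N=\begin{pmatrix}0&0\\1&0\end{pmatrix},
\]
where
\[
a=zu_x,\quad b=\tfrac14-z(u+\kappa)-z^2\sigma,\quad w=z(P-u^2-2\kappa u)+\tfrac12(u+\kappa)-\tfrac c4 .
\]
Then
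\begin{equation}\label{curv}
U_t-V_x+[U,W]=z^2DN .
\end{equation}
Indeed, the $(1,2)$ entry of the left side is $u_x-2ca=0$. The $(1,1)$ entry is $a_t+(ua)_x+w+cb=z(u_t+uu_x+P_x)_x$. The $(2,1)$ entry is
\[
b_t+(ub)_x-w_x-2aw=-z(u_t+uu_x+P_x)-z^2\bigl(\sigma_t+(u\sigma)_x-2u_x(u^2+2\kappa u-P)\bigr).
\]
Note that $[U,W]=[U,V]$ pointwise. The next lemma, also proved in the appendix, says that regularization creates no additional curvature.

\begin{lemma}\label{reg}
Let $R_\eps=U^\eps_t-V^\eps_x+[U^\eps,V^\eps]$. For $0<t_0<t_1$,
\[
\limsup_{\eps\to0}\|R_\eps\|_{L^1([t_0,t_1]\times\R)}\le|z|^2\,|D|([t_0,t_1]\times\R).
\]
\end{lemma}

\subsection{Weyl solutions}
We call \emph{pair} a couple $(v,\sigma)$ where $v\in H^1(\R)$ is real, $\sigma$ is a finite measure, $\upsilon=\sigma-(v')^2dx\ge0$ and $\|v\|_{L^2}^2+\sigma(\R)\le E_0$. Examples are $(u(t),u_x^2(t))$, its translates and their weak limits, and, by Jensen's inequality, $(u^\eps(t),\sigma^\eps(t))$.

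A pair defines a matrix $U$ as above. The solutions of $\Phi'=U\Phi$ are the vectors $\Phi=(f,f^{[1]})$, $f^{[1]}=f'-zv'f$, where $f\in H^1_{loc}$ satisfies $\mathfrak a_z(f,h)=0$ for all test functions $h$, with
\[
\mathfrak a_z(f,h)=\int f'h'+(\tfrac14-z\kappa)fh-z\int\bigl(vfh+v'(fh)'\bigr)-z^2\int fh\,d\upsilon .
\]
The function $f^{[1]}$ is locally of bounded variation, and we take it left continuous. The Wronskian of two solutions is constant. For bounded $z$, Gronwall's lemma gives $|\Phi(y)|\le C|\Phi(x)|$ when $|x-y|\le1$.

\begin{lemma}\label{weyl}
Let $(v,\sigma)$ be a pair and $\im z>0$, with $|z|$ in a compact subset of $]0,\infty[$.

{\rm(i)} Up to a factor, there is a unique nonzero solution $\Phi_\pm=(f_\pm,f_\pm^{[1]})$ that is square integrable near $\pm\infty$. The functions $m_\pm=f^{[1]}_\pm/f_\pm$ are holomorphic in $z$, and
\begin{gather}
\pm\im(m_\pm/z)\ge C^{-1}\im z\,(1+|m_\pm|^2),\label{herg}\\
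|\Phi_\pm(y)|^2\le\frac C{\im z}\,e^{-\im z\,|y-x|/C}\,|\Phi_\pm(x)|^2\qquad\text{if }\pm(y-x)\ge0 .\label{decay}
\end{gather}

{\rm(ii)} The function $g(x;z)=1/(m_--m_+)$ satisfies $\im(zg)>0$. It extends meromorphically to $\C\setminus[\frac1{4\kappa},\infty[$, with $g(x;\bar z)=\overline{g(x;z)}$ and
\begin{equation}\label{g0}
g(x;z)=1+2z(v(x)+\kappa)+O(z^2)\qquad\text{as }z\to0 .
\end{equation}

{\rm(iii)} If $(v_n,\sigma_n)$ are pairs with $v_n\rightharpoonup v$ in $H^1$ and $\sigma_n\to\sigma$ vaguely, then the corresponding $m_\pm$ converge at every point $x$ that is not an atom of $\sigma$.
\end{lemma}

\begin{proof}
We have $-\im(\mathfrak a_z(f,\bar f)/z)\ge|z|^{-2}\im z\int|f'|^2+\frac14|f|^2$. By the Lax--Milgram lemma there is $\Gamma_x\in H^1$, holomorphic in $z$, such that $\mathfrak a_z(\Gamma_x,h)=h(x)$ for all $h\in H^1$. Taking $h=\bar\Gamma_x$ gives $\im(z\Gamma_x(x))>0$. The restrictions of $\Gamma_x$ to the two sides of $x$ provide $f_\pm$, and uniqueness follows from the constancy of the Wronskian. Next,
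\[
-\bigl(\im(\bar ff^{[1]}/z)\bigr)'=\im z\,\Bigl(|z|^{-2}\bigl(|f'|^2+\tfrac14|f|^2\bigr)+|f|^2\upsilon\Bigr)
\]
for any solution. Since $\|v'f\|_{L^2(x,\infty)}\le C\|f\|_{H^1(x,\infty)}$, we obtain
\[
\im(\bar f_+f_+^{[1]}/z)(x)\ge C^{-1}\im z\int_x^\infty|\Phi_+|^2 .
\]
The last integral dominates $C^{-1}|\Phi_+(x)|^2$, which gives \eqref{herg}. The left side is at most $C|\Phi_+(x)|^2$, so the integral decays exponentially in $x$, which gives \eqref{decay}. The proof for $\Phi_-$ is the same.

The jump condition at $x$ shows that $g(x;z)=\Gamma_x(x)$. The form $\mathfrak a_z$ is a compact perturbation of its first term, which is invertible for $z\notin[\frac1{4\kappa},\infty[$. The analytic Fredholm theorem gives the meromorphic extension. At $z=0$ we have $\Gamma_x=e^{-|\cdot-x|/2}$, and \eqref{g0} is the first order perturbation formula.

For (iii), normalize the solutions $\Phi_{+,n}$ by $|\Phi_{+,n}(x)|=1$. They are locally bounded in $BV$, and their first components are locally bounded in $H^1$. Along a subsequence they converge pointwise and in $L^2_{loc}$, and the first components converge locally uniformly. We can thus pass to the limit in the integrated equation between two points that are not atoms of $\sigma$. By \eqref{decay} the limit is a multiple of $\Phi_+$. The same holds for $\Phi_-$.
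\end{proof}

\section{Transport of the spectral densities}\label{s3}
We parametrize the upper half-plane by
\[
z=\frac{k^2+\frac14}\kappa,\qquad c=\frac1{2z}=\frac{2\kappa}{1+4k^2},\qquad k=\xi+i\eta,\quad \xi,\eta>0 .
\]
The real $k$-axis corresponds to $c\in\,]0,2\kappa[$ and the imaginary axis to $c\notin[0,2\kappa]$. We write $C_k$ for constants that are locally bounded in the open quadrant but may blow up at its boundary.

\subsection{The Riccati equation}
Let $B=\bigl(\begin{smallmatrix}1&1\\ik&-ik\end{smallmatrix}\bigr)$. Then
\[
\sU=B^{-1}UB=\begin{pmatrix}ik+\alpha&\beta\\\gamma&-ik-\alpha\end{pmatrix},\qquad
\sV=B^{-1}VB=\begin{pmatrix}-ikc+\tilde\alpha&\tilde\beta\\\tilde\gamma&ikc-\tilde\alpha\end{pmatrix},
\]
where the six Greek letters denote linear combinations of $u,u_x,P,\sigma,u^2,uu_x,u\sigma$ whose coefficients are rational in $k$, with no pole except $k=0$. A computation gives
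\begin{equation}\label{alpha}
\alpha=\frac i{2k}(zu+z^2\sigma),\qquad\tilde\alpha=-\frac i{2k}(zP+z^2u\sigma).
\end{equation}
When $k$ is real, $U$ and $V$ are real, so that
\begin{equation}\label{real}
\re\alpha=\re\tilde\alpha=0,\qquad\gamma=\bar\beta,\qquad\tilde\gamma=\bar{\tilde\beta}\qquad(\eta=0).
\end{equation}
Put $\mu=u^2+u_x^2+P^2$ and $q=\mu+\sqrt\mu$. Then $\int\mu\,dx\le C$, and the seven functions above are $O(q)$.

For any pair we define
\[
s_\pm=\frac{ik\mp m_\pm}{ik\pm m_\pm},\qquad\text{so that}\qquad g=\frac i{2k}\,\frac{(1+s_+)(1+s_-)}{1-s_+s_-}.
\]
We often write $s$ for $s_+$. The reflection $x\mapsto-x$ exchanges $s_+$ and $s_-$. The number $m_0=ik/z$ has positive imaginary part. For $\im m>0$ we have $|m+m_0|\ge\max(|m+\bar m_0|,\im m_0)$, and so \eqref{herg} gives
\begin{equation}\label{schur}
|s_\pm|\le1+2|\re m_0|/\im m_0 .
\end{equation}
It also gives $|m_\pm|\le C_k$ and $|m_--m_+|\ge1/C_k$, whence $|1-s_+s_-|\ge1/C_k$.

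For a traceless matrix $X$, let $X\{s\}=X_{21}-2X_{11}s-X_{12}s^2$. Assume that $\sigma\in L^1$ and write $B^{-1}\Phi_+=A\,(1,s)$. Then
\begin{equation}\label{ric}
A_x=(ik+\alpha+\beta s)A,\qquad s_x=\sU\{s\},\qquad(s_-)_x=\beta+2(ik+\alpha)s_--\gamma s_-^2 .
\end{equation}
For two such pairs, with $\Delta$ denoting differences, \eqref{ric} yields
\begin{equation}\label{diff}
(A^1A^2\Delta s)_x=A^1A^2\bigl(\Delta\gamma-(s^1+s^2)\Delta\alpha-s^1s^2\Delta\beta\bigr).
\end{equation}
By \eqref{decay} and \eqref{schur}, it follows that
\begin{equation}\label{lip}
|\Delta s(x)|\le C_k\int_x^\infty e^{-(y-x)/C_k}|\Delta U(y)|\,dy .
\end{equation}
Thus $s$ is a Lipschitz function, with values in $L^2\cap L^\infty$, of the potential measured in $L^1+L^2$. Comparing with the zero pair, we see that $\|s_\pm\|_{L^2\cap L^\infty}\le C_k$ and that $s_\pm\to0$ as $|x|\to\infty$.

\subsection{An almost conservation law}
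We consider two regimes. In each of them we introduce a sign $\vs$, a constant $n_0$, the weights $n_\pm=n_0+\vs|s_\pm|^2$ (with $n=n_+$), a large parameter $\ell$ and error densities $\Er_\pm$. The constants $C$ may depend on the interval $I$, but not on $\ell$.

\smallskip
\noindent{\bf (B)} \emph{Near the band.} Here $\xi\in I$, a compact interval of $]0,\infty[$, and $0<\eta\le\frac12$. By \eqref{schur}, $|s_\pm|\le1+C\eta$. We take $\vs=-1$ and $n_0=1+K\eta$, with $K$ so large that $n_\pm\ge\eta$ for all pairs and all $\xi$ in a neighbourhood of $I$. We set
\[
\ell=\log(1/\eta),\qquad\Er_\pm=\frac\eta{n_\pm}\bigl(\mu+\sqrt\mu\,|s_\pm|\bigr).
\]

\noindent{\bf (G)} \emph{Near the gap.} Here $\eta\in I$, a compact interval of $]0,\infty[\,\setminus\{\frac12\}$, and $0<\xi\le\frac12$. We take $\vs=n_0=1$ and set
\[
\ell=\log(1/\xi),\qquad\tau_\pm=\frac{|s_\pm|}{\sqrt{1+|s_\pm|^2}},\qquad\Er_\pm=\mu+\sqrt\mu\,\tau_\pm .
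\]

In both regimes, let $\Er=\Er_++\Er_-$ and $\nu=\im(kc)/\eta$; the latter is bounded. We define
\begin{gather*}
\rho=\re\Bigl(\frac{iz^2}{2k}\sigma+\beta s\Bigr),\qquad J=-\re\Bigl(\frac i{2k}\bigl(\tfrac z2u^2-z^2u\sigma\bigr)+\tilde\beta s\Bigr),\\
\hat\rho=\vs\rho+\frac{\re(\bar s\,\sU\{s\})}n=\vs\bigl(\rho+\tfrac12\partial_x\log n\bigr),\qquad\hat J=\vs J-\frac{\re(\bar s\,\sV\{s\})}n .
\end{gather*}
These four functions have $L^1(\R)$ norm at most $C_k$, and $\rho$ is harmonic in $k$. Using $\vs n=\vs n_0+|s|^2$, we find
\begin{equation}\label{alg}
\frac{\re(\bar s\,\sU\{s\})}n+\vs\re(\beta s)=2\eta\frac{|s|^2}n+\frac{\re\bigl((\bar\gamma+\vs n_0\beta)s\bigr)-2|s|^2\re\alpha}n .
\end{equation}
The same identity holds for $\sV$, with tildes and with $\eta$ replaced by $-\im(kc)$. In regime (G) the last fraction is $O(q\tau_+)$. In regime (B), \eqref{real} shows that $\bar\gamma-n_0\beta$ and $\re\alpha$ are $O(\eta q)$, and likewise with tildes. In that regime the terms of $\rho$ and $J$ that do not contain $s$ are $O(\eta\mu)$, because they vanish for real $k$. In both regimes we therefore have the key relations
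\begin{equation}\label{key}
\hat\rho=2\eta\frac{|s|^2}n+O(\Er_+),\qquad\hat J=\nu\cdot2\eta\frac{|s|^2}n+O(\Er_+).
\end{equation}

\begin{proposition}\label{cons}
Let $t_0<t_1$ belong to $\T$ and let $\chi\in C^1(\R)$ be bounded with bounded derivative. Then
\[
\Bigl|\Bigl[\int\chi(x-\nu t)\hat\rho\,dx\Bigr]_{t_0}^{t_1}\Bigr|\le C\|\chi'\|_{L^\infty}\int_{t_0}^{t_1}\|\Er_+(t)\|_{L^1}dt+C_k\|\chi\|_{C^1}|D|([t_0,t_1]\times\R).
\]
\end{proposition}

\begin{proof}
We first replace $U,V$ by $U^\eps,V^\eps$, and $\sigma,u^2,u\sigma$ by their regularizations in the definitions of $\rho$ and $J$. We let $s$ and $A$ be associated with the pair $(u^\eps,\sigma^\eps)$, and put $\sR=B^{-1}R_\eps B$. By \eqref{diff} and \eqref{lip}, $s$ is $C^1$ in time with values in $L^2\cap L^\infty$. Hence $\Xi=s_t-\sV\{s\}$ is bounded in $x$. Cross differentiation gives the two identities
\begin{gather*}
(A^2\Xi)_x=A^2\,\sR\{s\},\\
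(\alpha+\beta s)_t-(\tilde\alpha+\tilde\beta s)_x=\sR_{11}+\sR_{12}s+\beta\Xi .
\end{gather*}
The first one and \eqref{decay} imply $\|\Xi\|_{L^1\cap L^\infty}\le C_k\|R_\eps\|_{L^1}$ at each time. From the second we subtract $\frac{iz}{2k}$ times the regularization of $u_t+(\frac12u^2+P)_x=0$. In view of \eqref{alpha}, this leaves
\[
\rho_t+J_x=\re(\sR_{11}+\sR_{12}s+\beta\Xi).
\]
Adding and subtracting $\frac12\partial_t\partial_x\log n$, we obtain
\[
\hat\rho_t+\hat J_x=\vs\re(\sR_{11}+\sR_{12}s+\beta\Xi)+\partial_x\Bigl(\frac{\re(\bar s\,\Xi)}n\Bigr).
\]
Testing against $\chi(x-\nu t)$ gives
\[
\Bigl|\Bigl[\int\chi\hat\rho\Bigr]_{t_0}^{t_1}-\int_{t_0}^{t_1}\!\!\int\chi'(\hat J-\nu\hat\rho)\Bigr|\le C_k\|\chi\|_{C^1}\|R_\eps\|_{L^1([t_0,t_1]\times\R)} .
\]
Now let $\eps\to0$. For $t\in\T$, $U^\eps(t)-U(t)$ and $V^\eps(t)-V(t)$ tend to $0$ in $L^1+L^2$, and the regularizations of $\sigma,u^2,u\sigma$ converge in $L^1$. By \eqref{lip}, the regularized $\hat\rho(t)$ and $\hat J(t)$ converge in $L^1(\R)$ to those of $u(t)$, and their norms stay below $C_k$. We conclude by dominated convergence, Lemma \ref{reg} and \eqref{key}.
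\end{proof}

The quantity that we shall transmit to the asymptotic profiles is
\[
\Theta=\vs\log\frac{n_+n_-}{n_0^2\,|1-s_+s_-|^2}.
\]
It satisfies $|\Theta|\le C_k(|s_+|^2+|s_-|^2)$. From \eqref{ric} we get
\[
\partial_x\log|1-s_+s_-|=-\re(\beta s_++\gamma s_-).
\]
Combining this with \eqref{alg} and its analogue for $s_-$, we find
\[
\Theta_x=4\eta\Bigl(\frac{|s_+|^2}{n_+}-\frac{|s_-|^2}{n_-}\Bigr)+O(\Er).
\]
Let $0\le\chi\le1$ and $\chi(x)=1$. Integrating $(\chi\Theta)_x$ over $]-\infty,x[$ and using \eqref{key}, we arrive at
\begin{equation}\label{theta}
\Theta(t,x)\le2\int\chi\,\hat\rho(t)+C\|\Er(t)\|_{L^1}+C_k\|\chi'\|_{L^\infty}.
\end{equation}

\begin{proposition}\label{prop}
Let $d>0$. There is $C=C(d,I)$ such that, if $t_n\in\T$ tends to $+\infty$ and $|x_n/t_n-\nu(k)|\ge d$ for large $n$, then
\[
\Theta(t_n,x_n;k)\le C\Bigl(\|\Er(t_n)\|_{L^1}+\frac1{t_n}\int_0^{t_n}\|\Er(t)\|_{L^1}dt\Bigr)+o(1)\qquad\text{as }n\to\infty,
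\]
where $k$ is fixed and the term $o(1)$ is bounded by $C_k$.
\end{proposition}

\begin{proof}
Choose $\phi\in C^1$ with $0\le\phi\le1$, $\phi(0)=0$ and $\phi=1$ outside $]-d,d[$. Apply Proposition \ref{cons} on $[t_0,t_n]$ with $\chi=\phi(\cdot/t_n)$, and then \eqref{theta} with the cutoff $\phi(\cdot/t_n-\nu)$. We obtain the stated inequality with $o(1)$ replaced by
\[
2\int\phi\Bigl(\frac{x-\nu t_0}{t_n}\Bigr)|\hat\rho(t_0,x)|\,dx+\frac{C_k}{t_n}+C_k|D|([t_0,\infty[\times\R).
\]
The first two terms tend to $0$ as $n\to\infty$, and the last one tends to $0$ as $t_0\to\infty$ in $\T$.
\end{proof}

\subsection{Estimates of the errors}
The two lemmas below concern a fixed time and are uniform in $t$. By reflection it suffices to prove them for $s=s_+$.

We use a standard consequence of the Poisson formula and of Harnack's inequality. Let $I'$ be an open interval containing $I$, and let $h\ge0$ be harmonic in $I'\times\,]0,1[$. Then the integrals of $h$ over the segments $I\times\{y\}$, $0<y\le\frac12$, are bounded by a constant times the value of $h$ at the centre of the rectangle. The pointwise estimates above are of course valid on such a larger rectangle.

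\begin{lemma}\label{band}
In regime {\rm(B)}, for all $t$ and $x$,
\[
\int_I\frac\eta{n_\pm(t,x)}\,d\xi\le\frac C\ell\qquad\text{and}\qquad\int_I\|\Er(t)\|_{L^1}\,d\xi\le\frac C{\sqrt\ell}.
\]
\end{lemma}

\begin{proof}
By \eqref{key}, Young's inequality and $n\ge\eta$, we have $\hat\rho\ge\eta|s|^2/n-C\mu$. Hence
\[
-\int_x^\infty\rho=\frac12\log\frac{n_0}{n(x)}+\int_x^\infty\hat\rho\ \ge\ \frac12\log\frac{n_0}{n(x)}+\int_x^\infty\eta\frac{|s|^2}n-C .
\]
The left side is harmonic in $k$, bounded below by $-C$, and bounded above by $C_k$. Its integral over $\xi\in I$ is therefore at most $C$. Thus
\[
\int_I\log\frac{n_0}{n(x)}\,d\xi\le C\qquad\text{and}\qquad\int_I\int_\R\eta\frac{|s|^2}n\,dx\,d\xi\le C .
\]
Distinguishing the cases $n\ge\sqrt\eta$ and $n<\sqrt\eta$, we see that $\eta/n\le\sqrt\eta+2\ell^{-1}\log(n_0/n)$. This proves the first estimate. It implies $\int_I\int_\R\eta\mu/n\le C/\ell$, and the second estimate follows by the Cauchy--Schwarz inequality.
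\end{proof}

\begin{lemma}\label{gap}
In regime {\rm(G)}, $\|\Er(t)\|_{L^1}\le C\sqrt\ell$ for all $t$.
\end{lemma}

\begin{proof}
Write $\tau=\tau_+$ and $L=\int\tau^2dx$, which is finite. It is enough to prove that $L\le C\ell$. From \eqref{ric},
\[
(\tau^2)_x=4\eta\,\tau^2(1-\tau^2)+O(q\tau),\qquad\partial_x\log|B^{-1}\Phi_+|^2=2\eta(2\tau^2-1)+O(q).
\]
Since $\tau$ vanishes at infinity, the first equation gives $\int\tau^2(1-\tau^2)\le C(1+\sqrt L)$.

Let $]x,y[$ be a component of $\{\tau^2>\frac23\}$. The second equation and \eqref{decay} give
\[
\tfrac23\eta\,(y-x)-C(1+\sqrt{y-x})\le\ell+C,
\]
so that $y-x\le C\ell$. Suppose that $\tau^2$ reaches $\frac34$ on this component. Then there is a subinterval $[x',y]$ on which $\tau^2$ stays in $[\frac23,\frac34]$ and passes from $\frac34$ to $\frac23$. By the first equation and Young's inequality,
\[
-\tfrac1{12}\ge\tfrac34\eta\,(y-x')-C\int_{x'}^yq\ge-C\int_{x'}^y\mu .
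\]
There are thus at most $C$ such components, and $\{\tau^2\ge\frac34\}$ has measure at most $C\ell$. Consequently $L\le C\ell+4\int\tau^2(1-\tau^2)\le C\ell+C(1+\sqrt L)$.
\end{proof}

\section{Rigidity of the asymptotic profiles}\label{s4}
In this section we prove Theorem \ref{rigid}. We may assume that $t_n\in\T$. Indeed, by \eqref{holder} and weak lower semicontinuity, there are $t_n'\in\T$ such that $|t_n'-t_n|\le1/n$ and
\[
\|u(t_n)\|_{H^1(x_n-R,x_n+R)}\le\|u(t_n')\|_{H^1(x_n-R,x_n+R)}+1/n,\qquad R=1,\dots,n .
\]
The two sequences have the same locally uniform limits, and strong convergence along $t_n'$ implies strong convergence along $t_n$.

Passing to a subsequence, we have
\[
u(t_n,\cdot+x_n)\rightharpoonup v\ \text{ in }H^1,\qquad u_x^2(t_n,\cdot+x_n)\to\sigma\ \text{ vaguely},
\]
where $(v,\sigma)$ is a pair. Below, $m_\pm$, $s_\pm$ and $g$ refer to this pair unless a time is indicated, and $x$ is a point that is not an atom of $\sigma$. By Lemma \ref{weyl}\,(iii), they are the limits of the corresponding quantities at $(t_n,x_n+x)$.

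\subsection{The profile is reflectionless}
\begin{proposition}\label{refl}
For almost every $z>\frac1{4\kappa}$, the argument of $g(x;z+i0)$ equals $\pi/2$.
\end{proposition}

\begin{proof}
As $\eta\to0$, $\nu(\xi+i\eta)$ converges locally uniformly to the group velocity
\[
c_g(\xi)=2\kappa\,\frac{1-4\xi^2}{(1+4\xi^2)^2},
\]
which takes the value $c_\infty$ at finitely many points at most. Let $I$ be a compact interval of $]0,\infty[$ avoiding these points. For small $\eta$, Proposition \ref{prop} applies to all $\xi\in I$ with the same $d$. Together with Lemma \ref{band} and dominated convergence, it gives
\[
\limsup_{n\to\infty}\int_I\Theta^+(t_n,x_n+x;\xi+i\eta)\,d\xi\le C\ell^{-1/2},
\]
where $\Theta^+=\max(\Theta,0)$. Since $|1-s_+s_-|^2=(1-|s_+|^2)(1-|s_-|^2)+|s_+-\bar s_-|^2$, we have
\[
e^\Theta\ge1+n_0^{-2}|s_+-\bar s_-|^2-K\eta\Bigl(\frac1{n_+}+\frac1{n_-}\Bigr).
\]
As $s_\pm$ are bounded, this implies $|s_+-\bar s_-|^2\le C(\Theta^++\eta/n_++\eta/n_-)$. Using Lemma \ref{band} again and letting $n\to\infty$, we obtain for the profile
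\[
\int_I|s_+-\bar s_-|^2(x;\xi+i\eta)\,d\xi\le C\ell^{-1/2}.
\]
The functions $\pm m_\pm/z$ and $zg$ map the upper half-plane into itself, so they have finite nonzero nontangential limits almost everywhere. Letting $\eta\to0$, we get $s_-=\bar s_+$, that is $m_-=\bar m_+$, almost everywhere on $I$. There $1/g=m_--m_+$ is purely imaginary, and $\im g\ge0$.
\end{proof}

\subsection{The profile has at most one eigenvalue}
\begin{proposition}\label{pole}
If $c_0\in\R\setminus[0,2\kappa]$ and $c_0\ne c_\infty$, then $1/(2c_0)$ is not a pole of $g(x;\cdot)$.
\end{proposition}

\begin{proof}
Write $c_0=2\kappa/(1-4\eta^2)$ with $\eta>0$, and let $k=\xi+i\eta$ be in regime (G). Then $\nu(k)\to c_0$ as $\xi\to0$. In this regime
\begin{equation}\label{gtheta}
|g|^2\le|k|^{-2}e^\Theta .
\end{equation}
Proposition \ref{prop} and Lemma \ref{gap} thus give $|g(x;z(k))|\le Ce^{C\sqrt\ell}$ for small $\xi$. At a pole we would have $|g(x;z(k))|\ge C^{-1}\xi^{-1}=C^{-1}e^\ell$.
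\end{proof}

\subsection{End of the proof of Theorem \ref{rigid}}\label{class}
Consider $G(\zeta)=-\zeta^{-1}g(x;1/(2\zeta))$. This function maps the upper half-plane into itself. It is meromorphic outside $[0,2\kappa]$, with no pole except possibly $c_\infty$. On the real axis outside $[0,2\kappa]$ it is real, and increasing away from the pole. By \eqref{g0},
\[
G(\zeta)=-\zeta^{-1}-(v(x)+\kappa)\zeta^{-2}+O(\zeta^{-3})\qquad\text{at infinity}.
\]
Its boundary argument is $\pi/2$ almost everywhere on $]0,2\kappa[$, by Proposition \ref{refl}.

If there is no pole, then $G>0$ on $]-\infty,0[$ and $G<0$ on $]2\kappa,\infty[$. If $c_\infty$ is a pole, these signs are the same, except that they are reversed between $c_\infty$ and some point $\zeta_0$ of the closed interval that joins $c_\infty$ to the nearest end of $[0,2\kappa]$. The bounded harmonic function $\arg G$ is determined by its boundary values, and it determines $G$ up to a positive factor. Hence
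\[
G(\zeta)=-\frac1{\sqrt{\zeta(\zeta-2\kappa)}}\qquad\text{or}\qquad G(\zeta)=-\frac{\zeta-\zeta_0}{(\zeta-c_\infty)\sqrt{\zeta(\zeta-2\kappa)}} .
\]
The expansion at infinity gives $v(x)=0$ in the first case and $v(x)=c_\infty-\zeta_0$ in the second.

If $c_\infty\in\R\setminus[0,2\kappa]$, we put $c=c_\infty$. Otherwise $v\equiv0$, and we pick any $c>2\kappa$. In all cases, and for all $x$ by continuity,
\begin{equation}\label{gform}
g(x;z)=\Lambda(z)\bigl(1+2zy(x)\bigr),\qquad y=v-c,\qquad\Lambda(z)=\frac1{(1-2cz)\sqrt{1-4\kappa z}} .
\end{equation}
Moreover $0\le v\le c-2\kappa$ if $c>2\kappa$, and $c\le v\le0$ if $c<0$.

Normalize $\Phi_\pm$ by $f_+f_-^{[1]}-f_+^{[1]}f_-=1$. Then $g=f_+f_-$. Set $h=f_+f_-^{[1]}+f_+^{[1]}f_-$. The system $\Phi'=U\Phi$ gives $g'=h+2zv'g$ and $h'=2f_+^{[1]}f_-^{[1]}+2bg$. Therefore
\[
2gh'=h^2-1+4bg^2
\]
in the sense of measures. By \eqref{gform}, $h=-4z^2\Lambda\vartheta$ with $\vartheta=yy'$, which is thus locally of bounded variation. Dividing by $\Lambda^2$, we obtain the polynomial identity
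\begin{multline*}
-8z^2(1+2zy)\vartheta'=16z^4\vartheta^2-(1-2cz)^2(1-4\kappa z)\\+\bigl(1-4z(v+\kappa)-4z^2\sigma\bigr)(1+2zy)^2 .
\end{multline*}
The coefficients of $z^2$, $z^3$ and $z^4$ yield
\begin{equation}\label{ode}
\vartheta'=\tfrac12\sigma+\tfrac32v^2+(2\kappa-c)v,\qquad y\sigma=v^2(y+2\kappa),\qquad y^2\upsilon=0 ,
\end{equation}
where the first relation has been used to simplify the second. On the open set $\{y\ne0\}$ we have $\upsilon=0$. There $v$ is smooth and solves
\begin{equation}\label{ode2}
yv''+\tfrac12(v')^2=\tfrac32v^2+(2\kappa-c)v,\qquad y(v')^2=v^2(y+2\kappa).
\end{equation}
In particular, $\sigma=0$ if $v\equiv0$. Assume now that $v\not\equiv0$.

If $c>2\kappa$, then $y$ never vanishes. At a point where $v$ is maximal, \eqref{ode2} gives $v=c-2\kappa$. By uniqueness for the second order equation, $v$ is a translate of $Q_c$, and $\upsilon=0$.

If $c<0$, then $y\ge0$. A zero of $v$ would be a zero of $v'$, and would force $v\equiv0$. So $v'$ does not vanish on $\{y>0\}$, and $v$ is strictly monotone on each component of this set. Such a component can be neither bounded nor equal to $\R$. Hence $\{y=0\}$ is a nonempty compact interval. It is a single point $x_0$, because the second relation in \eqref{ode} would give $2\kappa c^2=0$ in its interior. Thus $v=Q_c(\cdot-x_0)$. Finally $\vartheta^2=yv^2(y+2\kappa)$ tends to $0$ at $x_0$. So $\vartheta$ has no jump there, and the first relation in \eqref{ode} shows that $\upsilon=0$.

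In every case $\sigma=(v')^2dx$, which means that the convergence is strong in $H^1_{loc}$. \qed

\subsection{The set of asymptotic speeds}
Let $\Sigma$ be the set of $c$ for which a translate of $Q_c$ occurs as a limit in Theorem \ref{rigid}.

\begin{lemma}\label{null}
The set $\Sigma$ has Lebesgue measure zero.
\end{lemma}

\begin{proof}
We work in regime (G), where $H(t,k)=\int\rho\,dx=\int\hat\rho\,dx$. By Proposition \ref{cons} with $\chi=1$, $H(t,k)$ has a limit $H_\infty(k)$ as $t\to\infty$ in $\T$. By \eqref{key} and Young's inequality, $H\ge-C$. Since $H$ is harmonic in $k$ and $|H|\le C_k$, we have $\int_IH(t,\xi+i\eta)\,d\eta\le C$, and the same bound holds for $H_\infty$. By Fatou's lemma, $\liminf_{\xi\to0}H_\infty(\xi+i\eta)$ is finite for almost every $\eta\in I$.

Now let $c=2\kappa/(1-4\eta^2)$ belong to $\Sigma$. By \eqref{gform}, the function $g(x;\cdot)$ of the corresponding profile has a pole at $1/(2c)$. Then \eqref{gtheta}, \eqref{theta} with $\chi=1$, and Lemma \ref{gap} give $H_\infty(\xi+i\eta)\ge\ell-C\sqrt\ell$ for small $\xi$. This tends to $+\infty$ as $\xi\to0$.
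\end{proof}

\section{Soliton resolution}\label{s5}
We now prove Theorem \ref{main}.

\subsection{Construction of the solitary waves}
By Lemma \ref{null}, the set of amplitudes $\mathcal A=\{|Q_c(0)|:c\in\Sigma\}$ has measure zero. Fix $\delta>0$ outside $\mathcal A$, and let $Z(t)=\{x:|u(t,x)|\ge\delta\}$ and $R_0=1+E_0/\delta^2$. For $c\in\Sigma$, the set $\{|Q_c|\ge\delta\}$ is an interval, possibly empty, of length less than $R_0$. Arguing by contradiction, we deduce two facts from Theorem \ref{rigid}.
\begin{enumerate}
\item For each $R>R_0$ and all large $t$, no two points of $Z(t)$ are at a distance belonging to $[R_0,R]$.
\item There is $\delta_0>0$ such that, for all large $t$, every point of $Z(t)$ lies within $R_0$ of a point where $|u(t)|\ge\delta+\delta_0$. (Otherwise some profile would have amplitude exactly $\delta$.)
\end{enumerate}
By (1), the compact set $Z(t)$ consists of finitely many clusters of diameter less than $R_0$, whose mutual distances tend to infinity. In each cluster we choose a point where $|u(t)|$ is maximal, and we call these points $y_1(t)<\dots<y_{N(t)}(t)$.

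By \eqref{holder}, there is $t_*>0$ such that $\|u(t)-u(t')\|_{L^\infty}<\delta_0$ whenever $|t-t'|\le t_*$. For such large $t$ and $t'$, (2) shows that $y_i(t)\in Z(t')$ and $y_i(t')\in Z(t)$. Hence $N(t)$ is eventually constant, and
\begin{equation}\label{incr}
|y_i(t)-y_i(t')|\le R_0\qquad\text{if }|t-t'|\le t_* .
\end{equation}
It follows that $y_i(t)/t$ is bounded and that its set of limit points is an interval. This set is contained in $\Sigma$ by Theorem \ref{rigid}, so it is a single point $c_i$ by Lemma \ref{null}. Since $y_i(t)$ is a point of maximum, Theorem \ref{rigid} gives
\begin{equation}\label{yloc}
u(t,\cdot+y_i(t))\to Q_{c_i}\qquad\text{in }H^1_{loc}(\R).
\end{equation}

\subsection{Convergence of the velocities and uniform convergence}
We drop the index $i$ and write \eqref{CH} as
\[
u_t+cu_x=-\partial_x\bigl(\tfrac12u^2+P-cu\bigr).
\]
By \eqref{yloc} and \eqref{Q2}, the function in parentheses tends to $0$ uniformly at bounded distance from $y(t)$. Let $t_n\to\infty$ and $0\le t_n'-t_n\le t_*$. Integrating between $t_n$ and $t_n'$ and using \eqref{incr}, we find that
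\[
u\bigl(t_n',\cdot+y(t_n)+c(t_n'-t_n)\bigr)-u(t_n,\cdot+y(t_n))\to0
\]
in the sense of distributions. By \eqref{yloc}, this forces $y(t_n')-y(t_n)-c(t_n'-t_n)\to0$. We now interpolate the values of $y(t)-ct$ at the multiples of $t_*$ with a smooth, translation invariant partition of unity. This yields a $C^1$ function $x(\cdot)$ such that $x(t)-y(t)\to0$ and $\dot x(t)\to c$.

Let $\delta'<\delta$ both lie outside $\mathcal A$. Up to shifts tending to $0$, the waves constructed at level $\delta$ are exactly those of level $\delta'$ whose amplitude exceeds $\delta$. Letting $\delta$ decrease to $0$, we obtain a single family $(c_j,x_j)$ that satisfies \eqref{loc}. By \eqref{loc}, $\sum_jE(Q_{c_j})\le E_0$. Since $E(Q_c)\ge2Q_c(0)^2$, each sum $S_\delta$ is finite.

Let $\delta\notin\mathcal A$. At bounded distance from the centres of the waves in $S_\delta$, the difference $u-S_\delta$ tends to $0$ uniformly. Far from these centres, $|u|<\delta$ and $S_\delta$ is small. This proves \eqref{sup}. For $\delta\in\mathcal A$, we apply it with $\delta'\notin\mathcal A$ decreasing to $\delta$, and note that eventually $S_{\delta'}=S_\delta$.

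If $u$ is dissipative, \eqref{loc} shows that $Q_{c_j}'$ is bounded above. This is false for a cuspon, so $c_j>2\kappa$.

\subsection{Strong convergence outside the cone}
It remains to prove \eqref{cone}, for which we use an energy flux argument of the type found in \cite{MM} and \cite{Mo}. Fix $\delta<\theta'<\theta$. On the right of the cone we take $c_*=2\kappa+\theta'$ and a function $\phi$ with $\phi(0)=0$ and $\phi'=\psi^2$, where $\psi\in C_c^\infty(]0,\theta-\theta'[)$ and $\int\psi^2=1$. On the left we take $c_*=-\frac\kappa4-\theta'$, $\phi(0)=0$ and $\phi'=-\psi^2$, where $\psi\in C_c^\infty(]\theta'-\theta,0[)$ and $\int\psi^2=1$.

Write $\mathfrak e(v)=v^2+v_x^2$. Let $0<\delta'<\delta$ and $r=u-S_{\delta'}$, and let the sums below run over the waves in $S_{\delta'}$. By \eqref{Q} and \eqref{Q2}, $\Fl(Q_c)=c\,\mathfrak e(Q_c)$. By \eqref{loc}, all the cross terms tend to $0$ in $L^1(\R)$ as $t\to\infty$, so that
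\begin{equation}\label{split}
\begin{aligned}
\mathfrak e(u)&=\sum\mathfrak e\bigl(Q_{c_j}(\cdot-x_j)\bigr)+\mathfrak e(r)+o_{L^1}(1),\\
\Fl(u)&=\sum c_j\,\mathfrak e\bigl(Q_{c_j}(\cdot-x_j)\bigr)+\Fl(r)+o_{L^1}(1).
\end{aligned}
\end{equation}
By \eqref{sup}, the cubic part of $\Fl(r)$ has $L^1$ norm at most $C\delta'$ for large $t$. The quadratic part is $2\kappa(2r\,p*r-r^2)$. The ratio of its Fourier symbol to that of $\mathfrak e$ is
\[
2\kappa\,\frac{1-\zeta^2}{(1+\zeta^2)^2}\in[-\kappa/4,\,2\kappa].
\]
We apply this to the product of $r$ with $\psi((x-c_*t)/t_1)$, which produces commutators of size $O(1/t_1)$. For large $t\le t_1$ we get
\[
\int\phi'\Bigl(\frac{x-c_*t}{t_1}\Bigr)\bigl(\Fl(r)-c_*\mathfrak e(r)\bigr)dx\le C\delta'+C/t_1 .
\]
Since $x_j(t)/t\to c_j$, it follows that, as $t\to\infty$ and uniformly in $t_1\ge t$,
\begin{multline*}
\int\phi'\Bigl(\frac{x-c_*t}{t_1}\Bigr)\bigl(\Fl(u)-c_*\mathfrak e(u)\bigr)dx\\
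\le\sum(c_j-c_*)\,\phi'\Bigl(\frac{(c_j-c_*)t}{t_1}\Bigr)E(Q_{c_j})+C\delta'+o(1).
\end{multline*}
Now test \eqref{D} against $\phi((x-c_*t)/t_1)$ between two times $t_0<t_1$ of $\T$. The contribution of time $t_0$ tends to $0$ as $t_1\to\infty$, and that of $D$ is at most $|D|([t_0,\infty[\times\R)$. Letting $t_1\to\infty$ and then $t_0\to\infty$, we obtain
\[
\limsup_{t_1\to\infty,\ t_1\in\T}\int\phi\Bigl(\frac x{t_1}-c_*\Bigr)\mathfrak e(u(t_1))\,dx\le\sum\phi(c_j-c_*)E(Q_{c_j})+C\delta' .
\]
By \eqref{split}, the upper limit along $\T$ of $\int\phi(x/t-c_*)\,\mathfrak e(r(t))$ is at most $C\delta'$. The waves in $S_{\delta'}-S_\delta$ have speeds in $[-\delta,2\kappa+\delta]$, where $\phi(\cdot-c_*)$ vanishes. We may thus replace $r$ by $u-S_\delta$ and let $\delta'\to0$. This proves \eqref{cone} along $\T$, and for all $t$ by weak lower semicontinuity. \qed

\section{Asymptotic stability of the soliton}\label{s6}
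We prove Theorem \ref{stab}, and we may assume that $\eps_0$ is small. Let $d(v)$ and $d_0(v)$ be the distances in $H^1$ and in $L^2$ from $v$ to the set of translates of $Q_c$.

The soliton is a critical point of $cE-F$. Constantin and Strauss \cite{CS} verified the hypotheses of \cite[Section 3]{GSS} for this functional, so that its Hessian at $Q_c$ is coercive on the $H^1$-orthogonal complement of $\{Q_c,Q_c'\}$. Expanding at the nearest translate of $Q_c$, we get constants $M,C>0$ such that, when $d(v)$ is small,
\begin{equation}\label{coer}
C^{-1}d(v)^2\le(cE-F)(v)-(cE-F)(Q_c)+M\bigl(E(v)-E(Q_c)\bigr)^2 .
\end{equation}

We next compute the variation of $F$. From the regularized equations \eqref{CH} and \eqref{sig},
\begin{multline*}
\frac d{dt}\int u^\eps\sigma^\eps=\int\bigl(u_x^\eps(u\sigma)^\eps-(uu_x)^\eps\sigma^\eps\bigr)-\int P_x^\eps\sigma^\eps\\
+\int u^\eps\bigl(2u_x(u^2+2\kappa u-P)\bigr)^\eps-\int u^\eps D^\eps .
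\end{multline*}
The first integral tends to $0$ in $L^1_{loc}(dt)$ by \eqref{comm} below. The sum of the next two tends to $-\int P_x(\sigma-u^2)$. On the other hand, $\frac d{dt}\int(u^3+2\kappa u^2)=-\int P_x(3u^2+4\kappa u)$, and these two contributions add up to $-2\int P_x(P-P_{xx})=0$. Hence, in the sense of distributions in time,
\[
\frac d{dt}F(u)=-\int u\,D,\qquad\frac d{dt}E(u)=-\int D .
\]
Since $D\ge0$, the function $(c-\kappa)E(u)-F(u)$ is nonincreasing on $\T$ as long as $u\le c-\kappa$. Recall that $\max Q_c=c-2\kappa$. Moreover $u(t)\to u(0)$ in $H^1$ as $t\to0$, by weak continuity and the energy inequality.

The function $t\mapsto d_0(u(t))$ is continuous. Expanding the $H^1$ distance and using $E(u(t))\le E(u(0))$, we get
\[
d(u(t))^2\le C\bigl(\eps_1+d_0(u(t))\bigr).
\]
Thus, as long as $d_0(u)$ stays below a small fixed constant, \eqref{coer} applies and $u\le c-\kappa$. In addition, $\Delta=E(u(0))-E(u(t))$ then satisfies $0\le2M\Delta\le\kappa$. For such $t\in\T$,
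\[
C^{-1}d(u(t))^2\le C\eps_1-\kappa\Delta+2M\Delta^2\le C\eps_1 .
\]
A continuity argument and weak lower semicontinuity give $d(u(t))\le C\sqrt{\eps_1}$ for all $t\geq0$.

Finally, we apply Theorem \ref{main} with $\delta=\theta/2$. If $\eps_1$ is small, the set $\{|u(t)|>\delta\}$ has bounded diameter, and $\max u(t)$ is close to $c-2\kappa>\theta$. By \eqref{loc} and \eqref{sup}, $S_\delta$ consists of exactly one wave. It is a soliton $Q_{c^*}$ with $|c^*-c|\le C\sqrt{\eps_1}$, and \eqref{cone} completes the proof. \qed

\section{Appendix}
\subsection{Proof of Lemma \ref{adm}}
Differentiating \eqref{CH}, we have
\[
(u_x)_t+(uu_x)_x=\tfrac12u_x^2+u^2+2\kappa u-P .
\]
Let $\psi_R(y)=y^2$ for $|y|\le R$ and $\psi_R(y)=2R|y|-R^2$ otherwise. Since $u\in L^\infty(\R_+;H^1)$, the commutator lemma of DiPerna and Lions \cite{DL} allows us to renormalize this equation, as in \cite{XZ}:
\[
\psi_R(u_x)_t+(u\psi_R(u_x))_x=R\,u_x(|u_x|-R)^++\psi_R'(u_x)(u^2+2\kappa u-P).
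\]
If $u$ is dissipative, the first term on the right is nonpositive on any compact subset of $\{t>0\}$ once $R$ is large. Letting $R\to\infty$ and comparing with \eqref{sig}, we obtain $D\ge0$.

If $D\ge0$, then $D$ is a Radon measure. Test \eqref{D} against $\lambda(t)\chi(x/R)$, where $\chi$ is a cutoff equal to $1$ near the origin and $\lambda$ increases from $0$ to $1$ and then decreases to $0$. Since $\Fl(u)\in L^\infty(\R_+;L^1)$, letting $R\to\infty$ gives $\int\lambda\,dD=\int\lambda'E(u)\,dt\le E_0$. So $D$ is finite. \qed

\subsection{Proof of Lemma \ref{reg}}
Let $\Omega=[t_0,t_1]\times\R$ and $r(f,h)=(fh)^\eps-f^\eps h^\eps$. If $f,h\in L^\infty(\R_+;L^2)$, then $r(f,h)\to0$ in $L^1(\Omega)$. By \eqref{holder}, $|r(u,h)|\le C\sqrt\eps\,|h|^\eps$. Moreover,
\[
\sqrt\eps\,\bigl\||u_x|^\eps(t)\bigr\|_{L^\infty}\le\frac C\eps\int_{t-\eps}^{t+\eps}\sup_x\|u_x(t')\|_{L^2(x-\eps,x+\eps)}\,dt' .
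\]
The supremum is bounded, and tends to $0$ for each $t'$ because $u_x(t')\in L^2$. So the left side tends to $0$ in $L^1(t_0,t_1)$. Since $\sigma^\eps(t)$ is bounded in $L^1$, we conclude that
\begin{equation}\label{comm}
|r(u,\sigma)|+|u_x^\eps\,r(u,\sigma)|+|\sigma^\eps\,r(u,u_x)|+|u_x^\eps\,r(u,u)|\to0\quad\text{in }L^1(\Omega).
\end{equation}

Now $V^\eps=W^\eps-u^\eps U^\eps-Z$, where
\[
Z=\begin{pmatrix}Z_1&0\\Z_2&-Z_1\end{pmatrix},\qquad Z_1=z\,r(u,u_x),\qquad Z_2=-z\,r(u,u)-z^2r(u,\sigma).
\]
The only nonlinear entry of $[U,W]$ is the $(2,1)$ entry $-2aw$. Regularizing \eqref{curv}, we therefore find
\[
R_\eps=z^2D^\eps N+2r(a,w)N-\begin{pmatrix}Z_2&-2Z_1\\2(b^\eps Z_1-a^\eps Z_2)&-Z_2\end{pmatrix}.
\]
Up to an additive constant, $w$ belongs to $L^\infty(\R_+;L^2)$, and $b+z^2\sigma$ is bounded. By the first observation and \eqref{comm}, the last two terms tend to $0$ in $L^1(\Omega)$. Finally, $\limsup_{\eps\to0}\|D^\eps\|_{L^1(\Omega)}\le|D|(\Omega)$. \qed

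\end{document}
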